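\documentclass{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{question}[proposition]{Question}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[proposition]{Remark}
\newtheorem{example}[proposition]{Example}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Spc}{\mathcal{S}\mathrm{pc}}
\newcommand{\FSyn}{\mathcal{FS}\mathrm{yn}}
\newcommand{\Hilb}{\mathrm{Hilb}}
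\newcommand{\lci}{\mathrm{lci}}
\newcommand{\fr}{\mathrm{fr}}
\newcommand{\ori}{\mathrm{or}}
\newcommand{\mot}{\mathrm{mot}}
\newcommand{\bir}{\mathrm{bir}}
\newcommand{\st}{\mathrm{st}}
\newcommand{\MGL}{\mathrm{MGL}}
\newcommand{\MSL}{\mathrm{MSL}}
\newcommand{\KGL}{\mathrm{KGL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\CH}{\mathrm{CH}}
\newcommand{\Sym}{\mathrm{Sym}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator*{\colim}{colim}

\title{Stability and group completion via birational geometry of Hilbert schemes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the Hilbert scheme of local complete intersections of degree $d$ in affine space stabilizes motivically as $d$ grows. The stable range has order exactly $(\log d)^2$. We also remove the plus construction, in characteristic zero, from the Hilbert scheme models for the infinite loop spaces of the motivic sphere, $\MSL$ and $\MGL$. As an application, the rational Chow rings of these lci Hilbert schemes are generated by tautological classes, freely so in the stable range.
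\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Two theorems govern the symmetric groups $\Sigma_d$ for large $d$. Their homology stabilizes in a range linear in $d$ \cite{Nak}, and by Barratt--Priddy--Quillen the space $\Z\times B\Sigma_\infty^+$ is the infinite loop space of the sphere. The second theorem has a motivic form, in which finite sets are replaced by finite local complete intersections. It rests on the framed correspondences of Voevodsky and Garkusha--Panin, as developed in \cite{EHKSY1,EHKSY2}. Let $\Hilb^\lci_d(\A^N)$ be the Hilbert scheme of lci subschemes of degree $d$ of $\A^N$, and let $\Hilb^\ori_d(\A^N)$ and $\Hilb^\fr_d(\A^N)$ be its oriented and framed variants. Bachmann, Elmanto, Hoyois, Khan, Sosnilo and Yakerson \cite{BEHKSY} obtained motivic equivalences
\[
\Omega^\infty\one\simeq\Z\times\Hilb^\fr_\infty(\A^\infty)^+,\qquad
\Omega^\infty\MSL\simeq\Z\times\Hilb^\ori_\infty(\A^\infty)^+,\qquad
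\Omega^\infty\MGL\simeq\Z\times\Hilb^\lci_\infty(\A^\infty)^+ .
\]
The right hand sides involve a colimit over $d$, formed by adding points, and Quillen's plus construction. One would like to do without both.

\begin{question}\label{q:1}
Does $\Hilb^\lci_d(\A^\infty)$ stabilize as $d\to\infty$, and in what range?
\end{question}

\begin{question}\label{q:2}
Is the plus construction redundant in characteristic zero?
\end{question}

In positive characteristic the plus construction was removed in \cite{BEHKSY}, where characteristic zero was left open. As for Question~\ref{q:1}, the full Hilbert scheme $\Hilb_d(\A^\infty)$ is motivically equivalent to $B\GL_{d-1}$ \cite{HJNTY}, so it stabilizes in a linear range. The homotopies used there pass through schemes that are not lci. Stability for configuration spaces is known in \'etale motivic cohomology \cite{HP}. Work on the Wilson space hypothesis, surveyed in \cite{ABH}, concerns the infinite loop spaces of $\MGL$ and not the schemes of finite degree.

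The closest result we know is due to Bachmann and Elmanto \cite{BE}, and their idea is our starting point. They invert the open immersions of smooth schemes that contain all points of codimension $\le c$, and they study infinite loop spaces through the birational geometry of Hilbert schemes. Call a map a \emph{$c$-equivalence} if this localization inverts it. They compute the zeroth slice of the sphere from the rationality of Hilbert schemes, which says that adding a point is a $0$-equivalence. We prove the corresponding statement for every $c$.

Let $k$ be a perfect field. Let $\FSyn_d$ be the stack of finite syntomic (that is, finite flat lci) schemes of degree $d$. It is motivically equivalent to $\Hilb^\lci_d(\A^\infty)$. Let $\st\colon\FSyn_d\to\FSyn_{d+1}$ add a disjoint point.

\begin{theorem}\label{thm:stab}
There is an absolute constant $C$ such that the following hold for all $c\ge1$.
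\begin{enumerate}
\item If $d\ge e^{C\sqrt c}$, then $\st\colon\FSyn_d\to\FSyn_{d+1}$ is a $c$-equivalence.
\item If $d=2^{\lfloor\sqrt c\rfloor}-1$, then it is not a $c$-equivalence.
\end{enumerate}
\end{theorem}

The theorem is unstable and integral. In the framed and oriented cases its literal analogue is false (Remark~\ref{rem:real}). The answer to Question~\ref{q:2} is uniform in the three cases.

\begin{theorem}\label{thm:plus}
Over every perfect field there are motivic equivalences
\[
\Omega^\infty\one\simeq\Z\times\Hilb^\fr_\infty(\A^\infty),\qquad
\Omega^\infty\MSL\simeq\Z\times\Hilb^\ori_\infty(\A^\infty),\qquad
\Omega^\infty\MGL\simeq\Z\times\Hilb^\lci_\infty(\A^\infty).
\]
In the first two cases, the colimit over $d$ adds the points $\langle1\rangle$ and $\langle-1\rangle$ alternately.
\end{theorem}

Together, the two theorems approximate the degree zero component $\Omega^\infty_0\MGL$ by a single smooth quasi-projective variety.

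\begin{corollary}\label{cor:approx}
Let $c\ge1$, $N>c$ and $d\ge e^{C\sqrt c}$. Then $\Hilb^\lci_d(\A^N)\to\Omega^\infty_0\MGL$ is a $c$-equivalence. It induces isomorphisms on motivic cohomology in weights $\le c$ and on $\A^1$-homotopy sheaves in degrees $<c$.
\end{corollary}

This has a consequence in classical intersection theory. Let $\pi\colon Z\to\FSyn_d$ be the universal family and $\nu=-[L_\pi^\vee]$ its virtual normal bundle. For a homogeneous polynomial $P$ of positive degree in the Chern classes, put $\kappa_P=\pi_*P(\nu)$. For a nonempty partition $\lambda$, write $\kappa_\lambda$ for the class attached to $P=c_{\lambda_1}c_{\lambda_2}\cdots$. These classes are additive in $Z$ and are compatible with $\st$.

\begin{theorem}\label{thm:chow}
For all $d$ and $N$, the ring $\CH^*(\Hilb^\lci_d(\A^N))_\Q$ is generated by the classes $\kappa_\lambda$. If $c\ge 1$, $N>c$ and $d\ge e^{C\sqrt c}$, these classes satisfy no relations in codimension $\le c$.
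\end{theorem}

Here is the idea of Theorem~\ref{thm:stab}. Equip a finite lci scheme with a function to $\A^1$. Away from codimension $>c$, the function is an embedding outside a piece whose length is bounded in terms of $c$. The rest of the scheme is the zero locus of a polynomial, and division with remainder shows that such polynomials form an affine bundle over a space independent of $d$. This use of spaces of polynomials goes back to Arnold and Segal \cite{Seg}. The bound on the length is a statement about multiplicities in families of given codimension; estimates of this kind are due to Gabrielov--Khovanskii \cite{GK} and Pukhlikov \cite{Puk}, and we include a short proof of the one we need. For Theorem~\ref{thm:plus} we follow the strategy of \cite{BEHKSY}, which is to trivialize a cyclic permutation. The new ingredient is a family of schemes of degree $18$, built from binary cubic forms, that does so in every characteristic.

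\subsection*{Notation and conventions}
The field $k$ is perfect. We write $\Spc(k)$ for the $\infty$-category of motivic spaces and $L_\mot$ for motivic localization. Stacks are regarded as presheaves on smooth $k$-schemes. Dimensions and codimensions are computed over an algebraic closure of $k$. Chow groups of quotient stacks are those of \cite{EG}.

\section{Some birational geometry of lci Hilbert schemes}\label{sec:hilb}

The stack $\FSyn_d$ is the quotient of a smooth scheme by $\GL_d$, and it has dimension $0$. The disjoint union maps $\FSyn_d\times\FSyn_{d'}\to\FSyn_{d+d'}$ are representable and \'etale, because idempotents lift uniquely along nilpotent thickenings.

Let $\X_d$ be the stack of pairs $(Z,f\colon Z\to\A^1)$. It is a vector bundle of rank $d$ over $\FSyn_d$. The scheme $H_d^N=\Hilb^\lci_d(\A^N)$ is open in the $N$-fold direct sum of this bundle, so it is smooth of dimension $Nd$. The maps $H_d^N\to\X_d\to\FSyn_d$, the first of which remembers the first coordinate, are smooth. They are surjective if $N>d$.

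Following \cite{BE}, an open immersion is \emph{$c$-birational} if its complement has codimension $>c$. We use the same word for open substacks.

Fix $c\ge0$. For $s\ge1$ let $a(s)$ be the least integer $a$ with $\binom{s+a}{s}\ge c+2$. Put
\[
m(c)=\prod_{1\le s\le\sqrt c}a(s),\qquad \mu(c)=c(c+1)\,m(c).
\]
We always have $a(s)\le c+1$. Bernoulli's inequality gives
\[
\binom{s+31}{s}=\prod_{j=1}^{31}\Big(1+\frac sj\Big)\ge(1+s)^{1+\frac12+\dots+\frac1{31}}\ge(1+s)^4,
\]
so $a(s)\le31$ once $(1+s)^4\ge c+2$. Hence $m(c)\le(c+1)^{(c+2)^{1/4}}\,31^{\sqrt c}$. We may therefore fix a constant $C$ such that
\begin{equation}\label{eq:C}
2\mu(c)\le e^{C\sqrt c}\qquad\text{for all }c\ge1.
\end{equation}

\begin{lemma}\label{lem:germs}
Let $D>c$. Let $\mathcal P$ be the space of $N$-tuples $F$ of polynomials of degree $\le D$ in $N$ variables with $F(0)=0$. The closed subset of $\mathcal P$ where $\dim\OO_{\A^N,0}/(F)>m(c)$ has codimension $>c$.
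\end{lemma}
\begin{proof}
Suppose that it has an irreducible component $V$ of codimension $\le c$. Then $V$ is stable under linear substitutions in the source and target. The tuples whose linear part has corank $\ge r$ form a subset of codimension $r^2$. So $V$ contains a tuple $F$ whose linear part has corank $r\le\sqrt c$. Letting $t\to0$ in $t^{-1}F(tx)$, we see that $V$ contains this linear part. Hence it contains $(0,\dots,0,x_{r+1},\dots,x_N)$.

Let $W\subset\mathcal P$ be the affine subspace of tuples $(g_1,\dots,g_r,x_{r+1},\dots,x_N)$, where $g_s\in\bar k[x_1,\dots,x_r]$ has degree $\le a(s)$ and $g_s(0)=0$. Then $V\cap W$ is nonempty, so it has codimension $\le c$ in $W$.

We claim that the tuples in $W$ for which the origin is not an isolated zero have codimension $>c$. For such a tuple there is an $s\ge1$ such that $\{g_{s+1}=\dots=g_r=0\}\subset\A^r$ has dimension $s$ at the origin, and $g_s$ vanishes on one of its components through the origin. This component dominates $\A^s$ under some linear projection, and no nonzero polynomial pulled back from $\A^s$ vanishes on it. So, for fixed $g_{s+1},\dots,g_r$, the polynomial $g_s$ lies in a finite union of linear subspaces of codimension at least $\binom{s+a(s)}{s}-1>c$. This proves the claim.

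Thus $V\cap W$ contains a tuple with an isolated zero at the origin. By B\'ezout's theorem its multiplicity is at most $a(1)\cdots a(r)\le m(c)$, a contradiction.
\end{proof}

\begin{lemma}\label{lem:codim}
In $\FSyn_d$,
\begin{enumerate}
\item the schemes with a point of embedding dimension $\ge r$ have codimension $\ge r^2$;
\item the schemes with a geometric point of length $>m(c)$ have codimension $>c$.
\end{enumerate}
In particular, the \'etale schemes are dense.
\end{lemma}
\begin{proof}
We may work in $H_d^N$ for some $N>d$. Choose $D>\max(c,d)$, and let $p$ be the dimension of the space of polynomials of degree $\le D$. For $Z\in H^N_d$, these polynomials surject onto $\OO_Z$, and those in the ideal $I_Z$ generate it. So the $N$-tuples $F$ of elements of $I_Z$ of degree $\le D$ form a vector bundle over $H_d^N$ whose total space has dimension $Np$. In each fiber, the tuples that give a basis of $I_Z/I_Z^2$ are open and dense. For these, $Z$ is open and closed in the zero scheme of $F$. A given $F$ therefore arises in this way from only finitely many $Z$.

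If $V\subset\mathcal P$ is closed of codimension $j$, then the tuples that lie in $V$ after a translation of $\A^N$ form a set of dimension at most $N+\dim V=Np-j$. For (1), apply this to the tuples whose linear part has corank $\ge r$. For (2), apply it to the subset of Lemma~\ref{lem:germs}.
\end{proof}

\begin{corollary}\label{cor:embed}
The scheme $H_d^N$ is an $(N-1)$-birational open substack of the vector bundle over $\FSyn_d$ that classifies pairs $(Z,F\colon Z\to\A^N)$.
\end{corollary}
\begin{proof}
If $F$ is not an embedding, then it identifies two points or kills a nonzero tangent vector. The first condition has codimension $N$ in each fiber. At a point of embedding dimension $r\ge1$, the second has codimension $\max(N-r+1,0)$ in the fiber. By Lemma~\ref{lem:codim}(1) its total codimension is at least $r^2+N-r+1>N$.
\end{proof}

We now isolate the part of a scheme on which a function fails to be an embedding.

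\begin{definition}\label{def:core}
Let $Z\to S$ be finite syntomic and $f\colon Z\to\PP^1_S$ an $S$-morphism. A \emph{core} is an open and closed subscheme $B\subset Z$ such that
\begin{itemize}
\item $f(B)$ lies in $\A^1_S$ and is disjoint from $f(Z\setminus B)$;
\item the restriction of $f$ to $Z\setminus B$ is a closed immersion.
\end{itemize}
It is a \emph{$\mu$-core} if its degree over $S$ is everywhere $\le\mu$.
\end{definition}

The intersection of two $\mu$-cores is a $\mu$-core. For a geometric point $(Z,f)$ of $\X_d$, call $a\in\A^1$ \emph{bad} if the scheme $f^{-1}(a)$ has length $\ge2$. Equivalently, $f$ is not a closed immersion near $a$. Let $b(Z,f)$ be the total length of the connected components of $Z$ that lie over bad points.

\begin{proposition}\label{prop:core}
The condition $b\le\mu$ defines an open substack $\X_d^{\le\mu}\subset\X_d$, over which $\mu$-cores exist locally in the Nisnevich topology. If $\mu=\mu(c)$, then this open substack is $c$-birational.
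\end{proposition}
\begin{proof}
Let $(Z,f)\in\X_d(S)$, where $S$ is henselian local and $b\le\mu$ at the closed point. Then $Z$ is a disjoint union of local schemes. Let $B$ be the union of those whose closed point lies over a point of $\A^1$ near which the closed fiber of $f$ is not a closed immersion. Then $B$ has degree $b$, and it is a core by Nakayama's lemma. A $\mu$-core spreads out to a Nisnevich neighborhood, and its existence forces $b\le\mu$ on all fibers. This proves the first assertion.

If $b>\mu(c)=c(c+1)m(c)$, then one of the following occurs.
\begin{itemize}
\item There are at least $c+1$ bad points. In each $\X_e$, the pairs having a bad point are nowhere dense, since the \'etale schemes are dense in $\FSyn_e$. Our pair lies in the image of a product of $c+1$ such loci and one further factor, under an \'etale map $\X_{e_0}\times\dots\times\X_{e_c}\times\X_{e'}\to\X_d$. So this case has codimension $>c$.
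\item The function $f$ takes the same value at $c+2$ distinct points. This has codimension $c+1$ in each fiber of $\X_d\to\FSyn_d$.
\item Some point of $Z$ has length $>m(c)$. This has codimension $>c$ by Lemma~\ref{lem:codim}(2).\qedhere
\end{itemize}
\end{proof}

\section{The birational localizations}\label{sec:bir}

As in \cite[\S3]{BE}, let $L^c_\bir$ be the localization of $\Spc(k)$ at the $c$-birational open immersions of smooth schemes. The $c$-equivalences are the maps that it inverts. They satisfy two-out-of-three and are closed under colimits. We collect the standard facts that we need.

\begin{lemma}\label{lem:bir}
\begin{enumerate}
\item If $X$ is a smooth scheme with an action of $\GL_d$ and $U\subset X$ is an invariant $c$-birational open subscheme, then $[U/\GL_d]\to[X/\GL_d]$ is a $c$-equivalence.
\item A $c$-equivalence induces isomorphisms on motivic cohomology in weights $\le c$.
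\item A $c$-equivalence between pointed connected motivic spaces induces isomorphisms on $\pi_i^{\A^1}$ for $i<c$.
\item If $k=\mathbb C$, then the Betti realization of a $c$-equivalence becomes an equivalence after truncation to degrees $\le2c$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Torsors under $\GL_d$ are Zariski locally trivial, so the map is the colimit of the $c$-birational open immersions $U\times\GL_d^\bullet\to X\times\GL_d^\bullet$.

(2) Motivic cohomology of weight $q$ with supports in codimension $>q$ vanishes. So the spaces representing it are $L^c_\bir$-local for $q\le c$.

(3) The Postnikov truncations of a connected motivic space are motivic spaces \cite[Chapter 6]{Mor12}. It therefore suffices to show that a connected motivic space $W$ with $\pi_i W=0$ for $i\ge c$ is $L^c_\bir$-local. We may assume $c\ge2$. Torsors under the strongly $\A^1$-invariant sheaf $\pi_1W$ only depend on points of codimension $\le2$ \cite[\S2.2]{Mor12}, so $B\pi_1W$ is local. The higher stages of the Postnikov tower have fibers that are locally of the form $K(A,i)$, with $i<c$ and $A$ strictly $\A^1$-invariant. By the Gersten resolution \cite[Chapter 5]{Mor12}, the cohomology of $A$ with supports in codimension $>c$ vanishes in degrees $\le c$. Hence these stages are local as well.

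(4) Truncated Betti realization preserves colimits, and it inverts the removal of a closed subset of real codimension $\ge2c+2$.
\end{proof}

\begin{corollary}\label{cor:conn}
The map $H_d^N\to\FSyn_d$ is an $(N-1)$-equivalence. The motivic spaces $H_d^N$ and $\FSyn_d$ are connected.
\end{corollary}
\begin{proof}
The first claim follows from Corollary~\ref{cor:embed} and Lemma~\ref{lem:bir}(1). The locus $U\subset H_d^N$ where the first coordinate is a closed immersion is isomorphic to $\A^{Nd}$. It is dense by the case $c=0$ of Proposition~\ref{prop:core}. So $H_d^N\simeq H_d^N/U$, and the quotient of a smooth scheme by a dense open subscheme is $\A^1$-connected \cite[Lemma 6.1.4]{Mor05}. Finally, $\FSyn_d$ is motivically equivalent to $\colim_NH_d^N$ \cite[\S3.5]{EHKSY2}.
\end{proof}

\section{Proof of Theorem~\ref{thm:stab}}\label{sec:stab}

A new point cannot be placed in $\A^1$ without sometimes meeting a core, so we place it at infinity. Let $\varphi\in\OO(S)[x]$ have degree $\le e$ and be nonzero on every fiber. We write $V_e(\varphi)\subset\PP^1_S$ for the zero scheme of its homogenization of degree $e$. This is finite syntomic of degree $e$ over $S$.

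Let $\Y_d(S)$ be the groupoid of triples $(Z,f,\varphi)$, where
\begin{itemize}
\item $Z\in\FSyn_d(S)$;
\item $f\colon Z\to\PP^1_S$ is a closed immersion over some open neighborhood $U$ of $\infty_S$;
\item $\varphi$ is a polynomial as above, of degree $\le d$, such that $V_d(\varphi)$ is defined by the zeroth Fitting ideal of $f_*\OO_Z$.
\end{itemize}
Note that $f^{-1}(U)=V_d(\varphi)\cap U$. We define two maps
\[
\X_d\xrightarrow{\ \iota\ }\Y_d\xrightarrow{\ \st_\infty\ }\Y_{d+1}.
\]
The first sends $(Z,f)$ to $(Z,f,\chi_f)$, where $\chi_f$ is the characteristic polynomial of $f$. The second sends $(Z,f,\varphi)$ to $(Z^+,f^+,\varphi)$. Here $Z^+$ is obtained by gluing $f^{-1}(\A^1_S)$ and $V_{d+1}(\varphi)\cap U$ over $U\cap\A^1_S$, where they agree. It is finite over $\PP^1_S$ and syntomic over $S$, and it does not depend on $U$.

Both maps take cores to cores. The scheme underlying $\st_\infty\iota(Z,f)$ is $Z\sqcup S$.

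\begin{theorem}\label{thm:main}
Let $c\ge0$ and $d\ge2\mu(c)$. Then $\st\colon\FSyn_d\to\FSyn_{d+1}$ is a $c$-equivalence.
\end{theorem}
\begin{proof}
Put $\mu=\mu(c)$, and note that $d\ge c$. Let $R_p(d)$ be the stack of objects of $\Y_d$ equipped with a chain of $\mu$-cores $B_0\subset\dots\subset B_p$. Define $R'_p(d)$ in the same way from $\X_d$. These form simplicial objects, and $\iota$ and $\st_\infty$ induce maps
\begin{equation}\label{eq:zigzag}
R'_\bullet(d)\longrightarrow R_\bullet(d)\longrightarrow R_\bullet(d+1)\longleftarrow R'_\bullet(d+1).
\end{equation}

\emph{Step 1: the map $|R'_\bullet(d)|\to\FSyn_d$ is a $c$-equivalence, for every $d$.}
The fiber of $|R'_\bullet(d)|(S)\to\X_d(S)$ over $(Z,f)$ is the nerve of the poset of $\mu$-cores. This poset is closed under intersections, so its nerve is empty or contractible. By Proposition~\ref{prop:core}, the map $|R'_\bullet(d)|\to\X_d^{\le\mu}$ is then a Nisnevich local equivalence. The inclusion $\X_d^{\le\mu}\to\X_d$ is a $c$-equivalence by the same proposition and Lemma~\ref{lem:bir}(1). Finally, $\X_d\to\FSyn_d$ is a vector bundle.

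\emph{Step 2: the maps in \eqref{eq:zigzag} are $c$-equivalences in each simplicial degree.}
As sheaves, all four terms are coproducts indexed by the degree $b\le\mu$ of $B=B_p$. Fix $p$ and $b$, and let $\chi$ be the characteristic polynomial of $f|_B$.

For an object of $R_p(d)$ we have $\varphi=\chi\psi$ for a unique polynomial $\psi$ of degree $\le d-b$, and $f$ identifies $Z\setminus B$ with $V_{d-b}(\psi)$. The images of $B$ and $Z\setminus B$ are disjoint if and only if $\psi$ is invertible modulo $\chi$. Thus an object of $R_p(d)$ amounts to the following data:
\begin{itemize}
\item a pair $(B,f)\in\X_b(S)$, with a chain of cores $B_0\subset\dots\subset B_p=B$;
\item a polynomial $\psi$ of degree $\le d-b$ that is invertible modulo $\chi$ and nonzero on every fiber.
\end{itemize}
The object lies in $R'_p(d)$ exactly when $\psi$ is monic of degree $d-b$. The map $\st_\infty$ changes none of these data.

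Suppose that $b\ge1$. Then invertibility modulo $\chi$ implies that $\psi$ is nonzero on every fiber. Write $\psi=u+\chi q$ with $\deg u<b$. Since $d\ge2b$, the polynomial $q$ is an arbitrary polynomial of degree $\le d-2b$, and it is monic of degree $d-2b$ if and only if $\psi$ is monic of degree $d-b$. Let $W$ be the stack of tuples $(B_\bullet,f,u)$ with $u$ invertible modulo $\chi$. It does not depend on $d$. On the summands in question, \eqref{eq:zigzag} is the product of $W$ with maps
\[
\A^{d-2b}\longrightarrow\A^{d-2b+1}\longrightarrow\A^{d-2b+2}\longleftarrow\A^{d-2b+1}.
\]
These are motivic equivalences.

If $b=0$, then \eqref{eq:zigzag} reads
\[
\A^d\longrightarrow\A^{d+1}\setminus0\longrightarrow\A^{d+2}\setminus0\longleftarrow\A^{d+1}.
\]
Since $d\ge c$, all four schemes are $c$-birational open subschemes of affine spaces. They are therefore $c$-equivalent to a point.

\emph{Step 3.}
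By Step 2, the maps in \eqref{eq:zigzag} are $c$-equivalences after geometric realization. Step 1 for $d+1$ then shows that the forgetful map $|R_\bullet(d+1)|\to\FSyn_{d+1}$ is a $c$-equivalence. Hence so is the composite
\[
|R'_\bullet(d)|\to|R_\bullet(d)|\to|R_\bullet(d+1)|\to\FSyn_{d+1}.
\]
This composite is also $|R'_\bullet(d)|\to\FSyn_d\xrightarrow{\st}\FSyn_{d+1}$, so Step 1 for $d$ gives the result.
\end{proof}

In view of \eqref{eq:C}, this proves Theorem~\ref{thm:stab}(1). For the lower bound we use the following families.

\begin{example}\label{ex:test}
Let $T=\Gm^r$. Let $L_1,\dots,L_r$ be the tautological line bundles on $BT$, with first Chern classes $t_1,\dots,t_r$. The equations $x_1^2=\dots=x_r^2=0$ define a finite syntomic subscheme of degree $2^r$ in the total space of $\bigoplus L_i$. Its virtual normal bundle is pulled back from $BT$, so on this family
\[
\kappa_P=2^r\,P\Big(\sum L_i^{2}-\sum L_i\Big)\in\Z[t_1,\dots,t_r].
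\]
\end{example}

\begin{proof}[Proof of Theorem~\ref{thm:stab}(2)]
Let $r=\lfloor\sqrt c\rfloor$ and $P=\det(c_{r+j-i})_{1\le i,j\le r}$, which has degree $r^2\le c$. If $E\to F$ is a map of vector bundles of the same rank, then $P(F-E)$ is supported on the locus where the kernel has dimension $\ge r$ \cite[\S14.4]{Ful}. So $P(\nu)$ is supported on the points of embedding dimension $\ge r$ of the fibers of $\pi$. A local complete intersection has length at least $2^r$ at such a point. Thus $\kappa_P=0$ on $\FSyn_{2^r-1}$.

If $E$ and $F$ have rank $r$, then $P(F-E)$ is the top Chern class of $E^\vee\otimes F$. On the family of Example~\ref{ex:test} we obtain
\[
\kappa_P=2^r\prod_{i,j}(2t_j-t_i)\ne0 .
\]
Hence $\st^*\colon\CH^{r^2}(\FSyn_{2^r})\to\CH^{r^2}(\FSyn_{2^r-1})$ is not injective. By Lemma~\ref{lem:bir}(2), $\st$ is not a $c$-equivalence.
\end{proof}

\begin{remark}\label{rem:real}
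For framed or oriented schemes over $\mathbb R$, adding a point is never a $1$-equivalence. Indeed, the set of components of the real realization is invariant under $1$-equivalences. An oriented scheme of degree $d$ carries a nondegenerate symmetric bilinear form of rank $d$, whose signature is locally constant in families. A sum of $d+1$ copies of $\langle\mp1\rangle$ is therefore not in the component of any scheme obtained by adding $\langle\pm1\rangle$.
\end{remark}

\section{Proof of Theorem~\ref{thm:plus}}\label{sec:plus}

A \emph{framing} of a finite syntomic scheme $Z\to S$ is a path from $L_{Z/S}$ to $0$ in the $K$-theory space $K(Z)$. An \emph{orientation} is a trivialization of $\det L_{Z/S}$. We obtain maps of presheaves of commutative monoids under disjoint union
\[
\FSyn^\fr\to\FSyn^\ori\to\FSyn .
\]
We use two results from the literature.

\begin{theorem}[{\cite[\S3.5 and \S5.1]{EHKSY1}, \cite[\S3.4--3.5]{EHKSY2}}]\label{thm:rec}
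The group completions in $\Spc(k)$ of these three monoids are $\Omega^\infty\one$, $\Omega^\infty\MSL$ and $\Omega^\infty\MGL$. Their parts of degree $d$ are motivically equivalent to $\Hilb^\fr_d(\A^\infty)$, $\Hilb^\ori_d(\A^\infty)$ and $\Hilb^\lci_d(\A^\infty)$.
\end{theorem}

\begin{lemma}[{see \cite[\S5]{BEHKSY} or \cite{Nik}}]\label{lem:tel}
Let $M$ be a commutative monoid in $\Spc(k)$ and let $y\in M(k)$. Suppose that the cyclic permutation of $y+y+y$ is trivial in $\pi_1(M(k),3y)$. Then the telescope $\colim(M\xrightarrow{+y}M\xrightarrow{+y}\cdots)$ is the universal commutative monoid under $M$ in which $y$ is invertible.
\end{lemma}

From now on put $M=\FSyn^\fr$. The main point is the following.

\begin{proposition}\label{prop:cyclic}
There is a framed scheme $y\in M(k)$, with underlying scheme $\Spec k[s,t]/(s^2,t^3)$, for which the cyclic permutation of $y+y+y$ is trivial in $\pi_1((L_\mot M)(k),3y)$.
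\end{proposition}
\begin{proof}
\emph{Step 1: framings up to a class from the base.}
Let $K^0$ be the rank zero part of $K$-theory. Let $\overline M(S)$ be the space of triples consisting of a finite syntomic $\pi\colon Z\to S$, a point $\xi\in K^0(S)$, and a path from $L_{Z/S}$ to $\pi^*\xi$ in $K(Z)$. Then $M$ is the fiber of $\overline M\to K^0$ over $0$. The presheaf $K^0$ is a motivic space, and $L_\mot$ commutes with base change along maps of motivic spaces \cite[Proposition 3.15]{Hoy}. So we have a fiber sequence
\[
(L_\mot M)(k)\to(L_\mot\overline M)(k)\to K^0(k).
\]
In any fiber sequence, the image of $\pi_2$ of the base is central in $\pi_1$ of the fiber. Consequently, a loop in $(L_\mot M)(k)$ that becomes trivial in $(L_\mot\overline M)(k)$ is central.

\emph{Step 2: a family of degree $18$.}
Let $G=\SL_2$, with standard representation $E$, and let $Q\cong\A^4\setminus0$ be the space of nonzero cubic forms on $E$. Let $\ell=\OO(1)$ on $\PP(E)$. The zero scheme $Z\subset Q\times\PP(E)$ of the universal form is finite syntomic of degree $3$ over $Q$. In $G$-equivariant $K$-theory we have $[L_{Z/Q}]=\ell^{-2}-\ell^{-3}$. Put
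\[
Z'=\Spec_Z\big(\Sym(A\oplus B)/(A^{2},B^{3})\big),\qquad A=\ell^{-3},\quad B=\ell^{2}.
\]
This is finite syntomic of degree $18$ over $Q$, and
\[
[L_{Z'/Q}]=(\ell^{-2}-\ell^{-3})+(\ell^{-3}-\ell^{-6})+(\ell^{2}-\ell^{6})=(\ell^2+\ell^{-2})-(\ell^6+\ell^{-6}).
\]
On $\PP(E)$ we have $[E]=\ell+\ell^{-1}$, and hence $\ell^j+\ell^{-j}=[\Sym^jE]-[\Sym^{j-2}E]$ for $j\ge2$. So $[L_{Z'/Q}]$ is the pullback of a virtual representation $\xi$ of $G$ of rank $0$. Choosing a path between the two in $K([Z'/G])$, we obtain a map
\[
[Q/G]\to\overline M .
\]

\emph{Step 3: a null loop.}
The substitution $\gamma\colon(X,Y)\mapsto(-Y,X-Y)$ lies in $G(k)$. It fixes the form $q=XY(X-Y)$ and permutes its three roots cyclically. So it defines a loop in $[Q/G](k)$ based at $q$. Writing $\gamma$ as a product of elementary matrices gives $\gamma_t\in G(k[t])$ with $\gamma_0=1$ and $\gamma_1=\gamma$. After motivic localization, $\gamma_t$ is a homotopy from our loop to a loop coming from $Q$, namely $t\mapsto\gamma_tq$ or its inverse. But $Q\simeq S^3\wedge\Gm^{\wedge4}$ is $\A^1$-simply connected, by Morel's connectivity theorem \cite[Theorem 6.38]{Mor12}. Hence our loop is trivial in $(L_\mot[Q/G])(k)$.

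Let $\bar g$ be the image of this loop in $\overline M(k)$. It is trivial in $(L_\mot\overline M)(k)$, and therefore in $K^0(k)$. Since $K^0(k)$ is connected, $\bar g$ lifts to a loop $g$ in $M(k)$. By Step 1, the image of $g$ in $\pi_1((L_\mot M)(k))$ is central.

\emph{Step 4.}
The base point of $g$ is a framing of the fiber $Z'_q$. This scheme has three connected components, each isomorphic to $\Spec k[s,t]/(s^2,t^3)$, and $g$ permutes them cyclically. Let $y$ be one of the three framed components, and use $g$ to identify the other two with $y$. In the group
\[
\pi_1(M(k),3y)=\pi_1(M(k),y)\wr\Sigma_3
\]
we then have $g=(\alpha,1,1)\sigma$, where $\sigma$ is a $3$-cycle. The transposition $\tau$ of the last two factors commutes with $(\alpha,1,1)$ and conjugates $\sigma$ to $\sigma^{-1}$. In $\pi_1((L_\mot M)(k),3y)$, centrality gives $\tau g\tau^{-1}=g$, that is, $\sigma^{-1}=\sigma$. Since $\sigma^3=1$, we get $\sigma=1$.
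\end{proof}

A system of equations $F$ with finite zero scheme, having as many equations as variables, defines a framed scheme $V(F)$. Put $h=V(s^2)$, and put $\langle u\rangle=V(us)$ for $u\in k^\times$.

\begin{proof}[Proof of Theorem~\ref{thm:plus}]
Let $M'$ be the motivic localization of one of the three monoids. It receives a map from $L_\mot M$, so Lemma~\ref{lem:tel} applies to $M'$ and the image of $y$. By Lemma~\ref{lem:hyp}(1) below, the telescope along $y$ is the telescope along $h=\langle1\rangle+\langle-1\rangle$, which is $\Z\times\colim_dM'_d$.

A finite syntomic scheme over a local base is semilocal, so it admits a framing, which may be chosen to induce a given orientation. Moreover, the map from a presheaf to its motivic localization is locally surjective \cite[\S2, Corollary 3.22]{MV}. So $M\to M'$ is locally surjective, and Lemma~\ref{lem:hyp}(2) shows that the telescope is grouplike. By its universal property it is the group completion of $M'$. Now apply Theorem~\ref{thm:rec}.
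\end{proof}

It remains to supply the lemma. The argument for its second part follows \cite{BEHKSY}.

\begin{lemma}\label{lem:hyp}
\begin{enumerate}
\item In $\pi_0((L_\mot M)(k))$ we have $h=\langle u\rangle+\langle-u\rangle$ for all $u\in k^\times$, and $y=3h$.
\item If $S$ is local and essentially smooth over $k$, then every framed scheme over $S$ is a summand of a multiple of $h$ in $\pi_0((L_\mot M)(S))$.
\end{enumerate}
\end{lemma}
\begin{proof}
Over a semilocal scheme $Z$, any two framings differ, up to homotopy, by an element of $K_1(Z)=\OO(Z)^\times$. If $Z$ is local Artinian with residue field $k$, then this unit is linearly homotopic to a constant.

(1) Monic polynomials of the same degree are linearly homotopic. Replacing $t^e$ by $t^{e-1}(t-1)$ and using induction, we see that $V(t^e)$ is a sum of $e$ points of the form $\langle u\rangle$. In particular $h=\langle1\rangle+\langle-1\rangle$. The substitution $s\mapsto us$ multiplies the framing of $V(s^2)$ by $u$. So $h=\langle u\rangle\times h=\langle u\rangle+\langle-u\rangle$. Finally, $y=\langle u\rangle\times h\times V(t^3)$ for some $u$, and this equals $3h$.

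(2) Embed the framed scheme $Z$ in $\A^N_S$ with $N\ge1$, and let $I$ be its ideal. The framing is induced by a basis $f_1,\dots,f_N$ of $I/I^2$. The algebra $\OO(S)[x_1,\dots,x_N]/I^2$ is finite over $\OO(S)$. So for large $D$ we can lift $f_i$ to a polynomial
\[
F_i=x_i^D+(\text{terms of total degree}<D).
\]
Then $V(F)$ is finite syntomic over $S$, and it contains $Z$ as an open and closed framed subscheme. Scaling the lower order terms to zero deforms $V(F)$ into $V(x_1^D)\times\dots\times V(x_N^D)$. This is a sum of points $\langle u\rangle$, each of which is a summand of $h$ by (1).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:approx}]
The map is the composite
\[
H_d^N\to\FSyn_d\to\colim_e\FSyn_e\simeq\Omega^\infty_0\MGL .
\]
The first arrow is a $c$-equivalence by Corollary~\ref{cor:conn}, and the second by Theorem~\ref{thm:stab}(1). The last equivalence is Theorem~\ref{thm:plus}. All these spaces are connected by Corollary~\ref{cor:conn}, so Lemma~\ref{lem:bir}(2,3) applies.
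\end{proof}

\section{Proof of Theorem~\ref{thm:chow}}\label{sec:chow}

Write $p(i)$ for the number of partitions of $i$. Call a rational motive \emph{pure Tate} if it is a direct sum of motives $\Q(j)[2j]$ with $j\ge0$, each occurring finitely often. Its \emph{series} is the generating function of the multiplicities, and it records the dimensions of the rational Chow groups. Summands and tensor products of pure Tate motives are pure Tate.

\begin{lemma}\label{lem:motive}
The rational motive of $\Omega^\infty_0\MGL$ is pure Tate, with series $\prod_{i\ge1}(1-t^i)^{-p(i)}$.
\end{lemma}
\begin{proof}
Let $K_i=K(\Q(i),2i)$. We have equivalences
\[
\KGL_\Q\simeq\bigoplus_{i\in\Z}\Sigma^{2i,i}H\Q,\qquad \MGL_\Q\simeq\bigoplus_{i\ge0}(\Sigma^{2i,i}H\Q)^{\oplus p(i)};
\]
see \cite{Rio} and \cite[\S10]{NSO}. So rationalization gives maps
\[
B\GL\to\prod_{i\ge1}K_i,\qquad\Omega^\infty_0\MGL\to\prod_{i\ge1}K_i^{p(i)},
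\]
where infinite products mean colimits of finite products. On each Nisnevich stalk, these are maps of connected infinite loop spaces that induce isomorphisms on rational homotopy groups. They therefore induce isomorphisms on rational homology sheaves, and hence on rational motives.

The motive of $B\GL$ is pure Tate, with series $\prod(1-t^i)^{-1}$. The motive of $K_i$ is a summand of it, so it is pure Tate, say with series $h_i$, and $\prod h_i=\prod(1-t^i)^{-1}$. The powers of the tautological class of $K_i$ are nonzero, since they pull back to the powers of $\mathrm{ch}_i$. So $h_i\ge(1-t^i)^{-1}$ coefficientwise, and equality must hold for every $i$. The lemma follows from the second map.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:chow}]
We first show that, for fixed $j$ and large $d$, the monomials of codimension $j$ in the $\kappa_\lambda$ are linearly independent in $\CH^j(\FSyn_d)_\Q$. Take $r\ge j$ in Example~\ref{ex:test}. The $i$-th power sum of $\sum L_a^2-\sum L_a$ is $(2^i-1)\sum_at_a^i$. Hence the $\kappa_\lambda$ with $|\lambda|\le j$ are linearly independent in $\CH^{>0}(BT)_\Q$.

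Let $R$ be a nonzero polynomial of codimension $j$ in the $\kappa_\lambda$. Let $n\le j$ be the largest number of factors in a monomial of $R$, and let $R_n$ be the sum of the terms with $n$ factors. Evaluate $R$ on the disjoint union of $n$ copies of the family, over $(BT)^n$, with enough points added to reach degree $d$. By additivity, the component of the result in $\CH^{>0}(BT)_\Q^{\otimes n}$ is the full polarization of $R_n$, evaluated on linearly independent classes. This is nonzero.

By Corollary~\ref{cor:approx} and Lemma~\ref{lem:motive}, for large $d$ the dimension of $\CH^j(\FSyn_d)_\Q$ is the number of these monomials. So they form a basis. Theorem~\ref{thm:stab}(1) and Corollary~\ref{cor:conn} transfer this basis to $\CH^j(H_d^N)_\Q$ whenever $j\le c<N$ and $d\ge e^{C\sqrt c}$. This proves the second assertion.

For arbitrary $d$, Lemma~\ref{lem:onto} below shows that the monomials still span $\CH^j(\FSyn_d)_\Q$. They then span $\CH^j(H^N_d)_\Q$, since $H_d^N$ is open in a vector bundle over $\FSyn_d$.
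\end{proof}

\begin{lemma}\label{lem:onto}
For every $d$, the map $\st^*\colon\CH^*(\FSyn_{d+1})_\Q\to\CH^*(\FSyn_d)_\Q$ is surjective.
\end{lemma}
\begin{proof}
Let $F_d^{\ge e}\subset\FSyn_d$ be the open substack of schemes with at least $e$ reduced geometric points. Let $F_d^e=F_d^{\ge e}\setminus F_d^{\ge e+1}$, with its reduced structure. Disjoint union gives a map $F_{d-e}^0\times B\Sigma_e\to F_d^e$, where $B\Sigma_e$ is the stack of \'etale schemes of degree $e$. This map is \'etale and is an equivalence on geometric points, so it is an isomorphism.

The map $\st$ is \'etale, and the preimage of $F_{d+1}^{\ge e+1}$ is $F_d^{\ge e}$. On strata it is
\[
F^0_{d-e}\times B\Sigma_e\to F^0_{d-e}\times B\Sigma_{e+1},
\]
which induces an isomorphism on rational Chow groups. The localization sequences and descending induction on $e$ now show that $\CH^*(F_{d+1}^{\ge e+1})_\Q\to\CH^*(F_d^{\ge e})_\Q$ is surjective. Take $e=0$, and use that $F_{d+1}^{\ge1}$ is open in $\FSyn_{d+1}$.
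\end{proof}

\begin{example}
In the stable range, the dimensions of $\CH^j(\Hilb^\lci_d(\A^N))_\Q$ for $j=0,1,2,\dots$ are
\[
1,\ 1,\ 3,\ 6,\ 14,\ 27,\ \dots
\]
Let $k=\mathbb C$. By Lemma~\ref{lem:bir}(4), the homotopy and homology groups of the complex manifold $\Hilb^\lci_d(\A^N)(\mathbb C)$ in degrees $\le2c$ are independent of $N>c$ and $d\ge e^{C\sqrt c}$. By Lemma~\ref{lem:motive}, its rational cohomology in these degrees is the polynomial ring on the $\kappa_\lambda$.
\end{example}

\begin{example}
A multisingularity type of finite flat lci morphisms of degree $d$ defines a closed substack of $\FSyn_d$. By the proof of Theorem~\ref{thm:chow}, its rational class is a polynomial in the $\kappa_\lambda$. Universal formulas of this shape were found by Kazarian using complex cobordism \cite{Kaz}, and have been studied algebraically by Ohmoto \cite{Ohm}. Our argument gives them in every characteristic. It also shows that the polynomial is unique when $d$ is large compared to the codimension, and Theorem~\ref{thm:stab}(2) comes from an explicit relation when $d$ is small.
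\end{example}

\end{document}
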